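\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\A}{\mathbb{F}_q[T]}
\newcommand{\Kinf}{K_\infty}
\newcommand{\kk}{\Bbbk}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}

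\title[The distribution of $\alpha\pi$ modulo one in characteristic two]
{The distribution of $\alpha\pi$ modulo one in characteristic two: the exponent $\frac12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be any power of $2$, and let $\alpha,\beta\in\Fq((1/T))$ with $\alpha\notin\Fq(T)$. We prove that for every $\theta<\frac12$ there are infinitely many irreducible $\pi\in\A$ with $\nrm{\alpha\pi+\beta}<|\pi|^{-\theta}$, and we give an asymptotic formula for their number. The Riemann Hypothesis gives the exponent $\frac13$, and Molla recently obtained every exponent below $\sqrt2-1$ over sufficiently large fields of odd characteristic. Our result has no condition on the size of the field and holds in particular over $\FF_2$. It rests on a power-saving estimate for the M\"obius function in all short intervals and arithmetic progressions containing $X^\varepsilon$ polynomials of size $X$. The proof of this estimate uses no cohomology: we bound the level sets of an additive phase by constructing small spanning sets for the spaces of functions on them.
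\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

By Dirichlet's theorem, every real irrational $\alpha$ satisfies $\nrm{m\alpha}<1/m$ for infinitely many positive integers $m$, where $\nrm{\cdot}$ is the distance to $\mathbb Z$. Vinogradov~\cite{Vinogradov} was the first to obtain a result of this kind for primes. He showed that for every real $\beta$ the inequality
\begin{equation}\label{eq:classical}
\nrm{\alpha p+\beta}<p^{-\theta}
\end{equation}
has infinitely many prime solutions $p$ if $\theta<\frac15$. Vaughan~\cite{Vaughan} replaced $\frac15$ by $\frac14$, and successive applications of Harman's sieve led to Jia's exponent $\frac9{28}$~\cite{Jia}. For $\beta=0$, Matom\"aki~\cite{Matomaki} reached $\frac13$, which is also what the Generalised Riemann Hypothesis gives. Leung and Sachpazis~\cite{LS} go beyond $\frac13$ under the assumption that Siegel zeros exist, and they report an unpublished improvement of Matom\"aki's exponent by Maynard. One expects every $\theta<1$ to be admissible.

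Over $\Fq(T)$ the Riemann Hypothesis is available, and Baier and Molla~\cite{BM} used it to prove the analogue of the exponent $\frac13$ for odd $q\ge7$. Molla~\cite{Molla} extended this to all $q$. He also showed that every $\theta<\sqrt2-1$ is admissible for all $\alpha$, and every $\theta<\frac12$ for $\alpha$ with bounded partial quotients, provided that the characteristic $p$ is odd and $q$ is large in terms of $p$ and $\theta$. The smallest field in his table has $3^{11}$ elements. For $\alpha$ with infinitely many squarefree convergent denominators he obtained exponents tending to $1$ with $q$; these exceed $\frac13$ for $q>2956$. The restrictions on $q$ are inherited from the geometric estimates of Sawin and Shusterman~\cite{SS,SS2} and of Sawin~\cite{Sawin}, in which a power of $q$ has to absorb an exponentially large Betti number.

In this article we reach the exponent $\frac12$ for every irrational $\alpha$, every shift $\beta$ and every finite field of characteristic two. For these fields the best exponent in~\cite{Molla} that is valid for all $\alpha$ is $\frac13$.

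\subsection{The function field setting}
Except in Section~\ref{sec:limits}, $q=2^\nu$ is a fixed power of $2$. We write $\Kinf=\Fq((1/T))$ and $|x|=q^{\deg x}$, and $\nrm x$ denotes the distance from $x\in\Kinf$ to $\A$. A \emph{prime} is a monic irreducible polynomial. We let $\M_n$ be the set of monic polynomials of degree $n$, and $\I_d$ the space of the $q^d$ polynomials of degree less than $d$. As in~\cite{Molla}, $\theta(\alpha)$ is the supremum of all $\theta$ for which $\nrm{\alpha\pi}<|\pi|^{-\theta}$ holds for infinitely many primes $\pi$. For $\alpha,\beta\in\Kinf$ and integers $n,\kappa\ge0$ we define the \emph{Diophantine set}
\[
\V_n(\alpha,\beta,\kappa)=\{f\in\M_n:\ \nrm{\alpha f+\beta}<q^{-\kappa}\}.
\]
It is cut out by $\kappa$ affine linear equations, so its expected size is $q^{n-\kappa}$.

\subsection{Main results}
Our first theorem is an asymptotic formula for the primes in such a set. Here $\Lambda$ is the von Mangoldt function of $\A$.

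\begin{theorem}\label{thm:main}
Let $q$ be any power of $2$ and let $\varepsilon>0$. There is $c=c(q,\varepsilon)>0$ with the following property. Let $\alpha,\beta\in\Kinf$, and let $a,Q\in\A$ be coprime with $Q\neq0$ and $|\alpha-a/Q|\le|Q|^{-2}$. If $n\ge1$ and $\kappa\ge0$ are integers with
\begin{equation}\label{eq:range}
\kappa\le\bigl(\tfrac12-\varepsilon\bigr)n,\qquad \kappa+\varepsilon n\le\deg Q\le(1-\varepsilon)n,
\end{equation}
then
\[
\sum_{f\in\V_n(\alpha,\beta,\kappa)}\Lambda(f)=q^{n-\kappa}\bigl(1+O(q^{-cn})\bigr).
\]
The implied constant depends only on $q$ and $\varepsilon$.
\end{theorem}

Proper prime powers contribute $O(q^{n/2})$ to this sum. Taking $c\le\varepsilon$, we therefore have
\begin{equation}\label{eq:primecount}
\#\{\pi\in\M_n\text{ prime}:\ \nrm{\alpha\pi+\beta}<q^{-\kappa}\}=\frac{q^{n-\kappa}}{n}\bigl(1+O(q^{-cn})\bigr).
\end{equation}
Apart from the $\varepsilon$, the range for $\deg Q$ is best possible. If $\alpha=a/Q$, $\beta=0$ and $\deg Q\le\kappa$, then the Diophantine set consists of multiples of $Q$. If $\alpha=1/Q$, $\beta=1/T$, $\kappa\ge1$ and $\deg Q\ge n+2$, then it is empty.

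\begin{corollary}\label{cor:half}
Let $q$ be any power of $2$, let $\alpha\in\Kinf\setminus\Fq(T)$ and $\beta\in\Kinf$, and let $0<\theta<\frac12$.
\begin{enumerate}[label=\rm(\alph*)]
\item There are infinitely many primes $\pi$ with $\nrm{\alpha\pi+\beta}<|\pi|^{-\theta}$. In particular, $\theta(\alpha)\ge\frac12$.
\item If the irrationality exponent of $\alpha$ is less than $1+1/\theta$, for instance if it is at most $3$, then~\eqref{eq:primecount} holds with $\kappa=\lceil\theta n\rceil$ for all large $n$.
\end{enumerate}
\end{corollary}

Most of the work goes into the following estimate for the M\"obius function.

\begin{theorem}\label{thm:mobius}
Let $q$ be any power of $2$ and let $\varepsilon>0$. There is $\delta=\delta(q,\varepsilon)>0$ such that
\[
\sum_{x\in\I_d}\mu(f_0+Mx)\ll q^{d-\delta N}
\]
for all $f_0\in\M_N$, all nonzero $M\in\A$ and all integers $d$ with $\varepsilon N\le d\le N-\deg M$. The implied constant depends only on $q$ and $\varepsilon$.
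\end{theorem}

For the M\"obius function we can then treat the full range $\theta<1$, with no Diophantine hypothesis.

\begin{corollary}\label{cor:mobius}
Let $q$ be any power of $2$ and let $\varepsilon>0$. There is $\delta=\delta(q,\varepsilon)>0$ such that
\[
\sum_{f\in\V_n(\alpha,\beta,\kappa)}\mu(f)\ll q^{-\delta n}\,\#\V_n(\alpha,\beta,\kappa)
\]
uniformly for $\alpha,\beta\in\Kinf$ and $0\le\kappa\le(1-\varepsilon)n$.
\end{corollary}

\subsection{Relation to the level of distribution}
The case $M=1$ of Theorem~\ref{thm:mobius} gives cancellation in every interval of length $X^\varepsilon$, where $X=q^N$. The case $d=N-\deg M$ says that $\mu$ has level of distribution $1$ to every individual modulus. The Riemann Hypothesis gives such bounds only for $d\ge(\frac12+\varepsilon)N$. Sawin and Shusterman~\cite{SS} proved level $1-\varepsilon$ in odd characteristic for $q$ large in terms of $p$ and $\varepsilon$, and they asked whether their results extend to characteristic two. Sawin~\cite[Theorem~1.1]{Sawin} proved level $1-\varepsilon$ in every characteristic, for squarefree moduli and $q$ large in terms of $\varepsilon$. In Theorem~\ref{thm:mobius} the field does not depend on $\varepsilon$.

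\subsection{The idea of the proof}
To pass from $\mu$ to $\Lambda$ we follow Molla~\cite{Molla}. We write $\Lambda(f)$ as a sum over factorisations $f=DB$ weighted by $\mu(D)$. For small $D$ we count the cofactors $B$, and for large $D$ we use cancellation of $\mu(D)$ along progressions. We work with a single rational approximation to $\alpha$, and this avoids the losses from large partial quotients that lead to $\sqrt2-1$ in~\cite{Molla}.

The proof of Theorem~\ref{thm:mobius} has three parts.

\emph{A formula for $\mu$.} The idea of restricting $\mu$ to families $f+ws^p$ comes from Conrad, Conrad and Gross~\cite{CCG} and from Sawin and Shusterman~\cite{SS}. In characteristic two, $\mu$ is determined by Berlekamp's discriminant~\cite{Berlekamp}, which Carmon~\cite{Carmon} used to study correlations of $\mu$ as $q\to\infty$. We show that along a family $F=f+ws^8$ the function $\mu(F)$ is an additive character of a sum of residues. After a mild restriction on $s$, each residue is a polynomial of bounded degree over $\FF_2$, possibly divided by a linear form. The number of linear forms is $O(N)$, but it may be much larger than the number of variables.

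\emph{A prescribed local term.} We are free to choose the direction $w$. By a congruence condition at an auxiliary prime $\pi$, we arrange that the residues at $\pi$ contribute a polynomial with leading part $\Tr(Y^{2^r-1})$. This has degree $r$ over $\FF_2$, and $r$ can be any large constant.

\emph{An exponential sum.} It remains to show that the other terms cannot cancel this one. An inverse $1/x$ has very large degree over $\FF_2$, so differencing does not remove it. Instead we modify the filtration by degree in such a way that multiplication by each inverse raises it by a bounded amount, while the graded pieces can still be counted almost exactly. The prescribed term is then the leading term of the phase, and it shows that each level set of the phase contains at most about half of the points.

Bounding a set through the dimension of its space of functions is the method of Smolensky~\cite{Smolensky}. That the inverse function has multiples of unusually small degree was observed in cryptography by Nawaz, Gong and Gupta~\cite{NGG}; see also~\cite{FG}. The polynomial to which we finally reduce is the generalised inner product of~\cite{BNS}. No results from these papers are needed below.

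\subsection{Organisation of the paper}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:dioph} contains the facts on Diophantine sets that we need. The exponential sum is estimated in Section~\ref{sec:expsum}, and the formula for $\mu$ is derived in Section~\ref{sec:formula}. We prove Theorem~\ref{thm:mobius} and Corollary~\ref{cor:mobius} in Section~\ref{sec:proofmobius}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:half} in Section~\ref{sec:proofmain}. Section~\ref{sec:limits} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Divisors are monic, and implied constants may depend on $q$ and on the fixed parameters. We use the following standard facts (see~\cite[Lemma~2.1]{Molla}). A nonzero polynomial of degree $O(n)$ has at most $q^{o(n)}$ divisors. The sum $\sum_{D\in\M_k}\mu(D)$ equals $-q$ for $k=1$ and vanishes for $k\ge2$. Finally,
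\begin{equation}\label{eq:lambda}
\Lambda(f)=-\sum_{D\mid f}\mu(D)\deg D .
\end{equation}

Let $\kk$ be an algebraic closure of $\Fq$. For $x\in\kk$ we put
\[
\tr x=x+x^2+\dots+x^{2^{\nu-1}} .
\]
This map is additive, and on $\Fq$ it is the trace to $\FF_2$. So $\psi(x)=(-1)^{\tr x}$ is a nontrivial additive character of $\Fq$. For $x\in\kk$ we write $\bar x=1/x$ if $x\ne0$, and $\bar0=0$. We apply this notation pointwise to functions.

\subsection{Polynomial functions}\label{sec:polyfun}
Let $V$ be a vector space over $\FF_2$ of finite dimension $v$, and let $\OO$ be the algebra of all functions $V\to\kk$. The additive maps $V\to\kk$ form a $\kk$-vector space $V^*$ of dimension $v$. An \emph{affine} function is the sum of a constant and an element of $V^*$, which is called its \emph{linear part}.

For an integer $j\ge0$, let $\OO_j$ be the span of all products of at most $j$ affine functions. For real $u\ge0$ we put $\OO_u=\OO_{\lfloor u\rfloor}$, and for $u<0$ we put $\OO_u=0$. Then $\OO_v=\OO$. The square of an affine function is affine, so each $\OO_j$ is stable under squaring and under $\tr$. Put
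\[
\Gr=\bigoplus_{j\ge0}\OO_j/\OO_{j-1}.
\]
This graded algebra is generated by its part of degree one, which is $V^*$, and the square of any element of that part is zero. Since $\dim\Gr=2^v$, it follows that
\begin{equation}\label{eq:gr}
\Gr=\kk[\xi_1,\dots,\xi_v]/(\xi_1^2,\dots,\xi_v^2)
\end{equation}
for \emph{every} $\kk$-basis $\xi_1,\dots,\xi_v$ of $V^*$.

If $X:V\to\FF_{2^n}\subset\kk$ is affine, its \emph{conjugates} are the $n$ affine functions $X^{2^i}$ with $i\in\mathbb Z/n\mathbb Z$. We regard them as a family indexed by $i$.

\section{Diophantine sets}\label{sec:dioph}

The three lemmas of this section play the roles of Lemmas~3.1, 3.2 and~3.3 of~\cite{Molla}.

\begin{lemma}\label{lem:size}
For $\gamma,\beta\in\Kinf$ and integers $N,\kappa\ge0$,
\[
\bigl|\#\V_N(\gamma,\beta,\kappa)-q^{N-\kappa}\bigr|\le q^{N-\kappa}\,\#\{h\in\I_\kappa\setminus\{0\}:\ \nrm{h\gamma}<q^{-N}\}.
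\]
\end{lemma}

\begin{proof}
Let $\mathbf e(x)$ be the value of $\psi$ at the coefficient of $T^{-1}$ in $x\in\Kinf$. The sum $\sum_{h\in\I_\kappa}\mathbf e(hx)$ equals $q^\kappa$ if $\nrm x<q^{-\kappa}$, and vanishes otherwise. Hence
\[
\#\V_N(\gamma,\beta,\kappa)=q^{-\kappa}\sum_{h\in\I_\kappa}\mathbf e(h\beta+h\gamma T^N)\sum_{x\in\I_N}\mathbf e(h\gamma x).
\]
The term $h=0$ gives $q^{N-\kappa}$, and we apply the same orthogonality relation to the inner sum.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $|\alpha-a/Q|\le|Q|^{-2}$ with $(a,Q)=1$ and $\deg Q=s$. For integers $L,L'\ge0$,
\[
\#\{g\in\I_L\setminus\{0\}:\ \nrm{g\alpha}<q^{-L'}\}\le q^{L-L'}+q^{L-s}+q^{s-L'} .
\]
\end{lemma}

\begin{proof}
If $g\in\I_s$ is nonzero, then $\nrm{ga/Q}\ge q^{-s}>|g(\alpha-a/Q)|$, and so $\nrm{g\alpha}\ge q^{-s}$. The polynomials to be counted, together with $0$, form an $\Fq$-vector space. On this space the condition $\deg g<s$ amounts to $(L-s)^+$ linear equations, and the condition $\nrm{g\alpha}<q^{-s}$ to $(s-L')^+$ linear equations. Together they force $g=0$. The count is therefore at most $q^{(L-s)^++(s-L')^+}-1$, which implies the claim.
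\end{proof}

\begin{lemma}\label{lem:prog}
Let $\gamma,\beta\in\Kinf$, $N\ge\kappa\ge0$ and $d=\lfloor(N-\kappa)/2\rfloor$. There is a nonzero $M\in\A$ with $\deg M\le N-d$ such that $\V_N(\gamma,\beta,\kappa)$ is a disjoint union of progressions $f_0+M\I_d$.
\end{lemma}

\begin{proof}
The condition $\nrm{M\gamma}<q^{-\kappa-d}$ consists of $\kappa+d$ homogeneous linear equations. So it has a nonzero solution with $\deg M\le\kappa+d\le N-d$. For $x\in\I_d$ we have $\deg(Mx)<N$ and $\nrm{Mx\gamma}<q^{-\kappa}$. Thus $\V_N(\gamma,\beta,\kappa)$ is invariant under translation by the group $M\I_d$.
\end{proof}

\section{An exponential sum with many poles}\label{sec:expsum}

We use the notation of \S\ref{sec:polyfun}. The aim of this section is the following estimate.

\begin{proposition}\label{prop:expsum}
Let $m\ge2$, $r>4m$, $d$ and $L$ be integers. Let $Y:V\to\FF_{2^{n_0}}$ and $X_s:V\to\FF_{2^{n_s}}$ $(1\le s\le S)$ be affine maps, where
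\[
r<n_0\le d/2,\qquad n_1+\dots+n_S\le L .
\]
Suppose that any $d$ or fewer of the $n_0+n_1+\dots+n_S$ conjugates of these maps have linear parts that are linearly independent over $\kk$. Let $\mathcal X$ be the family of the conjugates of $X_1,\dots,X_S$, and let $\Phi:V\to\FF_2$ be a function of the form
\begin{equation}\label{eq:phase}
\Phi=\Tr_{\FF_{2^{n_0}}/\FF_2}\bigl(Y^{2^r-1}\bigr)+P_0+\sum_{x\in\mathcal X}P_x\,\bar x,\qquad P_0\in\OO_{r-1},\quad P_x\in\OO_{r-1-4m}.
\end{equation}
Then
\[
\frac1{\#V}\Bigl|\sum_{v\in V}(-1)^{\Phi(v)}\Bigr|\le\bigl(1-2^{1-r}\bigr)^{\lfloor n_0/(r+1)\rfloor}+2\,(2m)^{L/m}\,2^{-d/2}.
\]
\end{proposition}

If $L/d$ is bounded, then a large constant $m$ makes the second term exponentially small in $d$.

\subsection{Frames}
Consider a finite family of triples $(g_a,\omega_a,J_a)$, where $g_a\in\OO$, $\omega_a\ge0$ is real, and $J_a$ is a subfamily of a given finite family $\mathcal X$ of affine functions. We associate with it the filtration
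\[
\F_u=\sum_a g_a\,\OO_{u-\omega_a},\qquad \F_{<u}=\bigcup_{u'<u}\F_{u'}\qquad(u\in\mathbb R).
\]
It satisfies $\OO_j\F_u\subset\F_{u+j}$ for integers $j\ge0$.

\begin{definition}\label{def:frame}
The triples form an \emph{$m$-frame} for $\mathcal X$ if the following conditions hold.
\begin{enumerate}[label=(F\arabic*)]
\item There is an index $a$ with $g_a=1$ and $\omega_a=0$.
\item $xg_a\in\F_{<\omega_a+1}$ for all $a$ and all $x\in J_a$.
\item $\bar xg_a\in\F_{\omega_a+4m}$ for all $a$ and all $x\in\mathcal X$.
\item $\sum_a2^{-\#J_a}=1$.
\end{enumerate}
\end{definition}

Condition (F3) gives $\bar x\F_u\subset\F_{u+4m}$, so that the inverses act like polynomials of degree $4m$. Conditions (F2) and (F4) will ensure that using several generators $g_a$ costs almost nothing when we count dimensions.

\begin{lemma}\label{lem:frame}
Let $m\ge2$, and let $X:V\to\FF_{2^n}$ be affine. The conjugates of $X$ admit an $m$-frame with at most $(2m)^{n/m}$ triples.
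\end{lemma}

\begin{proof}
If $n<m$, the single triple $(1,0,\emptyset)$ will do. Indeed, $\bar x=x$ if $n=1$, and $\bar x=x^2x^4\cdots x^{2^{n-1}}\in\OO_{n-1}$ if $n\ge2$. From now on let $n\ge m$.

\emph{Step 1: construction.} Write $n=m_1+\dots+m_\ell$ with $m\le m_j<2m$, and put $\rho=1/(2n)$. Then $m_j\rho\le\frac12$ and $\ell\rho\le\frac12$. Define $y_1=X$ and $y_{j+1}=y_j^{2^{m_j}}$. Since $y_{\ell+1}=y_1$, we read $j$ modulo $\ell$. The conjugates of $X$ are the functions
\[
x_{j,i}=y_j^{2^i}\qquad(1\le j\le\ell,\ \ 0\le i<m_j).
\]
They all have the same zero set, and
\begin{equation}\label{eq:carry}
x_{j,i}\cdot\bigl(x_{j,i}\,x_{j,i+1}\cdots x_{j,m_j-1}\bigr)=y_{j+1}.
\end{equation}
For $0\le a<m_j$ we put
\[
h_{j,a}=\prod_{m_j-a\le i<m_j}x_{j,i},\qquad \omega_{j,a}=a(1-\rho),\qquad J_{j,a}=\{x_{j,i}:\ m_j-a-1\le i<m_j\},
\]
so that $h_{j,0}=1$. For $a=m_j$ we put
\[
h_{j,m_j}=\bar y_j,\qquad \omega_{j,m_j}=m_j(1-\rho)-1,\qquad J_{j,m_j}=\{x_{j,i}:\ 0\le i<m_j\}.
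\]
All the weights are nonnegative, and
\begin{equation}\label{eq:weights}
\omega_{j,m_j-1}=\omega_{j,m_j}+\rho .
\end{equation}
For a vector $\ba=(a_1,\dots,a_\ell)$ with $0\le a_j\le m_j$, let
\[
g_\ba=\prod_jh_{j,a_j},\qquad\omega_\ba=\sum_j\omega_{j,a_j},\qquad J_\ba=\bigcup_jJ_{j,a_j}.
\]
There are at most $(2m)^{n/m}$ such vectors. These triples satisfy (F1). They also satisfy (F4), because $\sum_{a<m_j}2^{-a-1}+2^{-m_j}=1$ for each $j$.

We make one change. Let $\ba^+=(m_j-1)_j$ and $\ba^-=(m_j)_j$. Since $h_{j,m_j-1}=y_{j+1}\bar y_j^{\,2}$, we have $g_{\ba^+}=g_{\ba^-}$, and $\omega_{\ba^+}>\omega_{\ba^-}$ by~\eqref{eq:weights}. The triple with index $\ba^+$ is therefore redundant, and we replace it by
\[
(\mathbf 1_{X=0},\ 0,\ J_{\ba^+}).
\]
This preserves the number of triples as well as (F1) and (F4). Let $\F$ be the resulting filtration. We have $g_\ba\in\F_{\omega_\ba}$ for all $\ba$, including $\ba^+$. Moreover,
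\begin{equation}\label{eq:nonzero}
\mathbf 1_{X\ne0}\,g_\ba\in\F_{\omega_\ba}\qquad\text{for all }\ba,
\end{equation}
since the left side equals $g_\ba$ if $\ba\ne0$, and $1+\mathbf 1_{X=0}$ if $\ba=0$. The new generator $\mathbf 1_{X=0}$ is annihilated by every conjugate and by every inverse of a conjugate. So it remains to check (F2) and (F3) for the functions $g_\ba$.

\emph{Step 2: proof of \textup{(F2)}.} Let $x=x_{j,i}\in J_\ba$, and put $a=a_j$. We write $\ba[b]$ for the vector $\ba$ with its $j$-th entry replaced by $b$. There are three cases.
\begin{itemize}[leftmargin=2em]
\item Let $a<m_j$ and $i=m_j-a-1$. If $i\ge1$, then $xg_\ba=g_{\ba[a+1]}$. If $i=0$, then $xh_{j,a}=y_{j+1}\bar y_j$, and so $xg_\ba=y_{j+1}g_{\ba[m_j]}$. Either way $xg_\ba\in\F_{\omega_\ba+1-\rho}$.
\item Let $a<m_j$ and $i\ge m_j-a$. By~\eqref{eq:carry},
\[
xh_{j,a}=y_{j+1}\prod_{m_j-a\le i'<i}x_{j,i'}\in\OO_a .
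\]
Hence $xg_\ba\in\OO_a\,g_{\ba[0]}\subset\F_{\omega_\ba+a\rho}$.
\item Let $a=m_j$. Then $xh_{j,a}=\mathbf 1_{X\ne0}\prod_{i'<i}x_{j,i'}$. By~\eqref{eq:nonzero}, the function $xg_\ba$ lies in $\F_{\omega_{\ba[0]}+m_j-1}=\F_{\omega_\ba+m_j\rho}$.
\end{itemize}
In each case the index of the filtration is less than $\omega_\ba+1$.

\emph{Step 3: proof of \textup{(F3)}.} Let $e(\ba)$ be the number of $j$ with $a_j=m_j$. We show by induction on $e(\ba)$ that
\begin{equation}\label{eq:borrow}
\bar y_j\,g_\ba\in\F_{\omega_\ba+2m-2+\rho e(\ba)}\qquad\text{for all }j.
\end{equation}
If $a_j<m_j$, then $\bar y_jg_\ba=h_{j,a_j}g_{\ba[m_j]}$ with $h_{j,a_j}\in\OO_{a_j}$, and
\[
a_j+\omega_{\ba[m_j]}=\omega_\ba+m_j-1-(m_j-a_j)\rho\le\omega_\ba+2m-2 .
\]
In particular this settles the case $e(\ba)=0$. If $a_j=m_j$, we use the identity $\bar y_j^{\,2}=h_{j,m_j-1}\bar y_{j+1}$, which gives
\[
\bar y_j\,g_\ba=\bar y_{j+1}\,g_{\ba[m_j-1]} .
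\]
Passing from $\ba$ to $\ba[m_j-1]$ lowers $e$ by one and raises the weight by $\rho$, by~\eqref{eq:weights}. So~\eqref{eq:borrow} follows from the induction hypothesis.

Since $\rho e(\ba)\le\frac12$, we obtain $\bar y_j\F_u\subset\F_{u+2m}$ for all $j$ and $u$. Finally, \eqref{eq:carry} gives $\bar x_{j,i}=x_{j,i}\cdots x_{j,m_j-1}\,\bar y_{j+1}\in\OO_{2m}\,\bar y_{j+1}$, and (F3) follows.
\end{proof}

\subsection{The leading term}

\begin{lemma}\label{lem:leading}
Let $2\le r<n_0$. Let $E$ be the commutative $\kk$-algebra with generators $\xi_i$ $(i\in\mathbb Z/n_0\mathbb Z)$ and relations $\xi_i^2=0$, and let $\Gamma=\sum_i\xi_i\xi_{i+1}\cdots\xi_{i+r-1}$. Then, with $t=\lfloor n_0/(r+1)\rfloor$,
\[
\dim E/\Gamma E\le2^{n_0-1}\bigl(1+(1-2^{1-r})^t\bigr).
\]
\end{lemma}

\begin{proof}
If an operator $\xi$ on a finite-dimensional vector space $W$ satisfies $\xi^2=0$, then $\dim W\le2\dim W/\xi W$. We keep the $rt$ variables $\xi_{j(r+1)+i}$ with $0\le j<t$ and $0\le i<r$, and apply this remark successively to all the other variables. The retained indices form $t$ cyclically separated runs of length $r$. Therefore
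\[
\dim E/\Gamma E\le2^{n_0-rt}\dim E'/\Gamma'E',
\]
where $E'=E_1\otimes\dots\otimes E_t$ and $\Gamma'=\Gamma_1+\dots+\Gamma_t$. Here $E_j$ is generated by the variables of the $j$-th run, and $\Gamma_j$ is their product.

Multiplication by $\Gamma_j$ on $E_j$ has square zero and rank one, so its homology (kernel modulo image) has dimension $2^r-2$. As the characteristic is two, multiplication by $\Gamma'$ is the tensor product differential on $E'$. By the K\"unneth formula its homology has dimension $(2^r-2)^t$. For an operator of square zero, the dimension of the cokernel is the mean of the dimension of the space and that of the homology. Thus $\dim E'/\Gamma'E'=\frac12\bigl(2^{rt}+(2^r-2)^t\bigr)$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:expsum}}
Take the frames given by Lemma~\ref{lem:frame} for $X_1,\dots,X_S$. For each choice of one triple from every frame, we form a new triple by multiplying the functions, adding the weights and taking the disjoint union of the families $J$. Conditions (F1)--(F4) carry over, since (F2) and (F3) involve only one factor at a time. We obtain an $m$-frame $(g_a,\omega_a,J_a)$ for $\mathcal X$ with at most $(2m)^{L/m}$ triples. (If $S=0$, it consists of the triple $(1,0,\emptyset)$.)

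Put
\[
G=\Tr\bigl(Y^{2^r-1}\bigr)=\sum_{i\bmod n_0}Y^{2^i}Y^{2^{i+1}}\cdots Y^{2^{i+r-1}}\in\OO_r .
\]
Fix $c\in\FF_2$, and let $Z=\{v\in V:\Phi(v)=c\}$. The function $G^\flat=G+\Phi+c$ agrees with $G$ on $Z$. By~\eqref{eq:phase} and (F3),
\begin{equation}\label{eq:lower}
G^\flat\F_u\subset\F_{u+r-1}\qquad\text{for all }u.
\end{equation}

Let $\mathfrak j_a\subset\Gr$ be the homogeneous ideal generated by the classes of the $x\in J_a$ in degree $1$ and the class of $G$ in degree $r$. Choose a homogeneous basis of $\Gr/\mathfrak j_a$, and lift each of its elements of degree $j$ to $\OO_j$. Call the resulting set $\mathcal B_a$. Let $\mathcal U\subset\OO$ be spanned by the functions vanishing on $Z$ and by all the products $g_ab$ with $b\in\mathcal B_a$. We claim that $\mathcal U=\OO$.

By (F1) it suffices to show that $g_a\OO_j\subset\mathcal U$ for all $a$ and all integers $j\ge0$. If this fails, choose a counterexample with $u=\omega_a+j$ minimal. Then $\F_{<u}\subset\mathcal U$. Every $P\in\OO_j$ can be written as
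\[
P=B+\sum_{x\in J_a}xA_x+GA'+A'',
\]
with $B$ in the span of $\mathcal B_a$, with $A_x,A''\in\OO_{j-1}$, and with $A'\in\OO_{j-r}$. We multiply by $g_a$. The product $g_aB$ lies in $\mathcal U$ by definition. The products $g_axA_x$ lie in $\F_{<u}$ by (F2), and $g_aA''\in\F_{u-1}$. Finally, $g_aGA'$ agrees on $Z$ with $G^\flat g_aA'$, which lies in $\F_{u-1}$ by~\eqref{eq:lower}. Hence $g_aP\in\mathcal U$, a contradiction. This proves the claim.

The restrictions of the products $g_ab$ therefore span the space of all functions on $Z$, and so
\[
\#Z\le\sum_a\dim\Gr/\mathfrak j_a .
\]
Suppose that $\#J_a\le d/2$. Then the linear parts of the $x\in J_a$ and of the $n_0$ conjugates of $Y$ are independent, so they extend to a basis of $V^*$. By~\eqref{eq:gr} and Lemma~\ref{lem:leading},
\[
\dim\Gr/\mathfrak j_a\le\#V\cdot2^{-\#J_a}\cdot\tfrac12\bigl(1+(1-2^{1-r})^t\bigr),\qquad t=\lfloor n_0/(r+1)\rfloor .
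\]
If $\#J_a>d/2$, then $\mathfrak j_a$ contains at least $d/2$ independent elements of degree one, and $\dim\Gr/\mathfrak j_a\le\#V\cdot2^{-d/2}$. Summing over $a$ with the help of (F4), we find that
\[
\frac{\#Z}{\#V}\le\frac12+\frac12(1-2^{1-r})^t+(2m)^{L/m}2^{-d/2}.
\]
This holds for both values of $c$. For the larger of the two level sets, $2\#Z/\#V-1$ is the absolute value of the mean of $(-1)^\Phi$, and the proposition follows. \qed

\section{\texorpdfstring{The M\"obius function along families of eighth powers}{The Moebius function along families of eighth powers}}\label{sec:formula}

We write $F^{[k]}$ for the Hasse derivatives of a rational function $F$, defined by $F(T+U)=\sum_kF^{[k]}(T)U^k$. Thus $F^{[1]}=F'$ and $(FG)^{[k]}=\sum_iF^{[i]}G^{[k-i]}$. For an eighth power, the Hasse derivatives of orders $1$ to $7$ vanish.

\begin{lemma}\label{lem:berlekamp}
Let $F\in\A$ be squarefree of degree $N$, and put $F_k=F^{[k]}$. Then
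\[
\mu(F)=\pm\,\psi\Bigl(\sum_{F(t)=0}t^3\,\frac{F_2^3+F_1F_2F_3+F_1^2F_4}{F_1^3}(t)\Bigr),
\]
where the sign depends only on $q$ and $N$.
\end{lemma}

\begin{proof}
We first recall Berlekamp's argument~\cite{Berlekamp}. Let $t_1,\dots,t_N\in\kk$ be the roots of $F$, and put $u_{ij}=t_i/(t_i+t_j)$ for $i\ne j$, so that $u_{ji}=1+u_{ij}$. Let $\gamma=\sum_{i<j}u_{ij}$. The map $t\mapsto t^q$ permutes the roots, and $\gamma^q+\gamma$ is the number of inversions of this permutation modulo $2$. The sign of the permutation is $(-1)^N\mu(F)$. Hence $b=\gamma^2+\gamma$ lies in $\Fq$, we have $\tr b=\gamma^q+\gamma$, and
\[
\mu(F)=(-1)^N\psi(b).
\]

Since $u_{ij}^3+u_{ji}^3=1+u_{ij}+u_{ij}^2$, we can rewrite $b$ as
\[
b=\binom N2+\sum_it_i^3\sum_{j\ne i}\frac1{(t_i+t_j)^3}.
\]
Now $F(t_i+U)=F_1(t_i)\,U\prod_{j\ne i}\bigl(1+U/(t_i+t_j)\bigr)$. So the $k$-th elementary symmetric function of the elements $1/(t_i+t_j)$ with $j\neq i$ is $e_k=F_{k+1}(t_i)/F_1(t_i)$. By Newton's identities the sum of their cubes is $e_1^3+e_1e_2+e_3$, and the lemma follows.
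\end{proof}

For $f,w\in\A$ we put
\begin{equation}\label{eq:R}
G_k=wf^{[k]}+w^{[k]}f\quad(1\le k\le4),\qquad R=T^3\,\frac{G_2^3+G_1G_2G_3+G_1^2G_4}{G_1^3},
\end{equation}
where $R$ is defined whenever $G_1\ne0$. If $\deg f,\deg w\le N$, then $\deg G_k\le2N-k$. So $R$ is a quotient of polynomials of degree at most $6N$, and it has at most $6N$ poles on $\mathbb P^1(\kk)$, counted with multiplicity.

\begin{lemma}\label{lem:residue}
Let $f,w\in\A$ be coprime with $G_1\ne0$, and let $F=f+ws^8$ with $s\in\A$. If $(F,G_1)\ne1$, then $\mu(F)=0$. Otherwise
\[
\mu(F)=\pm\,\psi\Bigl(\sum_t\Res_t R\,\frac{dF}F\Bigr),
\]
where $t$ runs over $\infty$ and the distinct roots of $G_1$, and the sign depends only on $q$ and $\deg F$.
\end{lemma}

\begin{proof}
For $1\le k\le4$ we have $F^{[k]}=f^{[k]}+w^{[k]}s^8$, and hence $G_k=wF^{[k]}+w^{[k]}F$. In particular $F\neq0$. At a root $t$ of $F$ we have $w(t)\ne0$ and $G_k(t)=w(t)F^{[k]}(t)$. So $F$ is squarefree if and only if $(F,G_1)=1$. In that case the sum in Lemma~\ref{lem:berlekamp} equals $\sum_{F(t)=0}R(t)$, which is the sum of the residues of $R\,dF/F$ at the roots of $F$. The residue theorem on $\mathbb P^1$ completes the proof.
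\end{proof}

Next we prescribe the residues at one prime. Let $r\ge3$ and $K=2^r-1$, and let $\pi$ be a prime. By the Chinese remainder theorem there is a unique $\phi_\pi\in\kk[T]$ of degree less than $(4K+5)\deg\pi$ such that
\[
\phi_\pi\equiv1+(T-t)^2+(T-t)^{4K+3}\pmod{(T-t)^{4K+5}}
\]
for every root $t$ of $\pi$. These conditions are Galois invariant, so $\phi_\pi\in\A$. We call a pair $(f,w)$ \emph{$r$-adapted to $\pi$} if
\begin{equation}\label{eq:adapted}
\pi\nmid w\qquad\text{and}\qquad f\equiv\phi_\pi w\pmod{\pi^{4K+5}} .
\end{equation}

\begin{lemma}\label{lem:special}
Let $(f,w)$ be $r$-adapted to $\pi$. Then $G_1\ne0$ and $\pi\mid G_1$. Let $t_0$ be a root of $\pi$, and put $F_y=f+w(\pi y)^8$. Then, for $y\in\I_d$,
\[
\tr\sum_{\pi(t)=0}\Res_tR\,\frac{dF_y}{F_y}=\Tr_{\FF_{|\pi|}/\FF_2}\Bigl(\bigl(\pi'(t_0)\,y(t_0)\bigr)^{2^r-1}\Bigr)+P(y),
\]
where $P$ belongs to $\OO_{r-1}$ on the $\FF_2$-vector space $\I_d$.
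\end{lemma}

\begin{proof}
Fix a root $t$ of $\pi$, and put $z=T-t$ and $\phi=f/w$. By~\eqref{eq:adapted},
\[
\phi=1+O(z^2),\qquad\phi'=z^{4K+2}\bigl(1+O(z^2)\bigr),\qquad\phi^{[2]}=1+O(z^4).
\]
The Leibniz rule gives $G_1=w^2\phi'$ and $G_2=w^2\phi^{[2]}+ww'\phi'$. This proves the assertions on $G_1$. It also shows that $R=T^3(1+O(z^4))/\phi'^3$. Since $(1+O(z^2))^2=1+O(z^4)$, we get
\[
\Omega:=R\phi'=(t+z)^3\,z^{-8K-4}\bigl(1+O(z^4)\bigr).
\]
Thus $\Omega$ has a pole of order at most $8K+4$, and its coefficient of $z^{-8K-1}$ equals $1$.

From $F_y=w(\phi+(\pi y)^8)$ we obtain
\[
\frac{dF_y}{F_y}=\frac{dw}w+\sum_{j\ge0}\frac{(\pi y)^{8j}}{\phi^{j+1}}\,\phi'\,dz .
\]
The first term does not depend on $y$. The term with index $j$ contributes
\[
c_j(y)=\Res_t\ \Omega\,\phi^{-j-1}(\pi y)^{8j}\,dz
\]
to the residue. For $j>K$ the differential is regular, so $c_j=0$. For $j<K$ the binary expansion of $j$ has at most $r-1$ ones. Then $y^{8j}$ is a product of at most $r-1$ polynomials $y^{2^i}$, whose coefficients are additive in $y$, and so $c_j\in\OO_{r-1}$. For $j=K$ we have
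\[
\phi^{-K-1}=\phi^{-2^r}=1+O(z^8),\qquad(\pi y)^{8K}=z^{8K}\bigl((\pi'(t)y(t))^{8K}+O(z^8)\bigr),
\]
and therefore $c_K(y)=(\pi'(t)y(t))^{8K}$. We sum over $t$ and apply $\tr$. The lemma follows because the trace to $\FF_2$ is unchanged by taking eighth powers.
\end{proof}

\section{Proof of Theorem~\ref{thm:mobius}}\label{sec:proofmobius}

We first obtain cancellation along a single adapted family. Then we cover a progression evenly by such families.

\subsection{A single family}

\begin{proposition}\label{prop:family}
For every $\lambda\in(0,1)$ there is an integer $r=r(q,\lambda)\ge3$ with the following property. For every $\eta$ with $0<\eta\le\lambda/(8\nu)$ there is $\delta>0$ such that
\[
\sum_{y\in\I_d}\mu\bigl(f+w(\pi y)^8\bigr)\ll q^{d-\delta N}
\]
whenever $f\in\M_N$, $\pi$ is a prime of degree $\lfloor\eta N\rfloor$, the pair $(f,w)$ is $r$-adapted to $\pi$, and
\begin{equation}\label{eq:degrees}
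d\ge\lambda N,\qquad\deg w+8\deg\pi+8d\le N .
\end{equation}
Both $\delta$ and the implied constant depend only on $q$, $\lambda$ and $\eta$.
\end{proposition}

\begin{proof}
Choose integers $b\ge1$ and $m\ge2$ with
\begin{equation}\label{eq:parameters}
12\cdot2^{-b}\le\frac\lambda2,\qquad(2m)^{2\nu/m}\le2^{\lambda/16},
\end{equation}
and put $r=b+4m+2$. We may assume that $N$ is large.

\emph{Step 1: common factors.} Let $h$ be the monic greatest common divisor of $f$ and $w$. Write $f=hf_1$ and $w=hw_1$, and put
\[
F=F_y=f_1+w_1(\pi y)^8 .
\]
The pair $(f_1,w_1)$ is coprime and $r$-adapted to $\pi$. From now on $G_1$ and $R$ are given by~\eqref{eq:R} for this pair. Every $F_y$ is coprime to $\pi w_1$, and by~\eqref{eq:degrees} it is monic of degree $N_1=N-\deg h$. For $y\in\I_d$ define
\begin{equation}\label{eq:Phi}
\Phi(y)=\tr\sum_t\Res_tR\,\frac{dF_y}{F_y},
\end{equation}
where $t$ runs over $\infty$ and those roots of $G_1$ at which $F_y$ does not vanish. This set of points is Galois stable, so $\Phi(y)\in\FF_2$. The value $\mu(hF_y)$ equals $\mu(h)\mu(F_y)$ if $(h,F_y)=1$, and is zero otherwise. By Lemma~\ref{lem:residue} it is therefore enough to bound
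\[
\Sigma=\sum_{\substack{y\in\I_d\\(F_y,hG_1)=1}}(-1)^{\Phi(y)} .
\]

\emph{Step 2: poles of high order.} Let $\mathcal Z$ consist of $\infty$ and the roots of $G_1$ that are not roots of $\pi$. For $t\in\mathcal Z$, let $v_t\ge0$ be the order of the pole of $R$ at $t$. For finite $t$ we put $z=T-t$ and $F^*=F$. For $t=\infty$ we put $z=1/T$ and $F^*=T^{-N_1}F$. In both cases $F^*$ is a polynomial in $z$ whose coefficients are affine functions of $y$, and $dF/F-dF^*/F^*$ does not depend on $y$. If $F^*(t)\ne0$, then
\begin{equation}\label{eq:local}
\Res_tR\,\frac{dF^*}{F^*}=\Res_t\Bigl(R\,(F^*)^{-2^b}\prod_{0\le i<b}(F^*)^{2^i}\,dF^*\Bigr).
\end{equation}
In the factor $(F^*)^{-2^b}$, only the class of $F^*$ modulo $z^{k_t}$ matters, where $k_t=\max(1,\lceil v_t/2^b\rceil)$.

Call $t$ \emph{deep} if $v_t>2^b$. Thus $k_t=1$ when $t$ is not deep. As $R$ has at most $6N$ poles, \eqref{eq:parameters} gives
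\[
\sum_{t\text{ deep}}k_t\le2^{1-b}\sum_tv_t\le\frac{\lambda N}2\le\frac d2 .
\]
Let $H\in\A$ be the product of the factors $(T-t)^{k_t}$ over the finite deep points. Put $k=k_\infty$ if $\infty$ is deep, and $k=0$ otherwise. We split $\I_d$ into cosets of its subgroup $H\I_{d_1}$, where
\[
d_1=d-k-\deg H\ge d/2 .
\]
On each coset, $F^*$ is constant modulo $z^{k_t}$ at every finite deep point. The same is true at $t=\infty$, since by~\eqref{eq:degrees} two values of $F$ on a coset differ by a polynomial of degree at most $N_1-8k-8$.

\emph{Step 3: the coprimality condition.} Fix a coset $\mathcal C=y_0+H\I_{d_1}$. We may assume that $F_y$ is coprime to $H$ on $\mathcal C$, because otherwise $\mathcal C$ contributes nothing to $\Sigma$. Let $\Pi$ be the product of the primes that divide $hG_1$ but not $\pi w_1H$. The contribution of $\mathcal C$ to $\Sigma$ is
\begin{equation}\label{eq:sieve}
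\sum_{g\mid\Pi}\mu(g)\sum_{\substack{y\in\mathcal C\\g\mid F_y}}(-1)^{\Phi(y)} .
\end{equation}
Since $\deg\Pi\le3N$, there are $q^{o(N)}$ divisors $g$. Each of them is squarefree, so raising to the eighth power permutes the residues modulo $g$. As $g$ is coprime to $\pi w_1H$, the condition $g\mid F_{y_0+Hx}$ defines exactly one residue class of $x$ modulo $g$.

If $\deg g>d_1/2$, the inner sum in~\eqref{eq:sieve} has at most $q^{d_1/2}\le q^{d_1-\lambda N/4}$ terms. Otherwise it runs over a progression
\[
y=y_1+gHx,\qquad x\in V:=\I_{d_2},\qquad d_2=d_1-\deg g\ge\lambda N/4 .
\]

\emph{Step 4: the shape of the phase.} We regard $\Phi$ as a function of $x\in V$ and go through the points $t$ in~\eqref{eq:Phi}.
\begin{itemize}[leftmargin=2em]
\item By Lemma~\ref{lem:special}, the roots of $\pi$ contribute $\Tr(Y^{2^r-1})$ and an element of $\OO_{r-1}$. Here $Y=\pi'(t_0)y(t_0)$ is an affine map from $V$ to $\FF_{2^{n_0}}$, with $n_0=\nu\deg\pi$.
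\item Let $t\in\mathcal Z$ be deep, or equal to $\infty$, or a root of $w_1$. Then $F^*$ is a fixed unit modulo $z^{k_t}$. We may thus replace $(F^*)^{-2^b}$ in~\eqref{eq:local} by a fixed power series, and the residue lies in $\OO_{b+1}$.
\item The roots of $g$ do not occur in~\eqref{eq:Phi}.
\item The remaining points are the roots of the primes $\varpi\mid G_1$ with $\varpi\nmid\pi w_1gH$. They are not deep. By~\eqref{eq:local}, such a point contributes $P_t\cdot\overline{F(t)}^{\,2^b}$ with $P_t\in\OO_{b+1}$ to the sum of the residues. This remains correct when $F(t)=0$, because $\bar0=0$.
\end{itemize}
For each prime $\varpi$ in the last item, choose a root $t_\varpi$ and put $X_\varpi=F(t_\varpi)$. This is an affine map from $V$ to the field with $2^{\nu\deg\varpi}$ elements, and $F(t)^{2^i}$ is one of its conjugates for every root $t$ of $\varpi$ and every $i\ge0$. Note that $b+1=r-1-4m$. So after applying $\tr$ we see that $\Phi$ has the form~\eqref{eq:phase}. Since $\deg G_1\le2N$, we may take $L=2\nu N$.

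\emph{Step 5: linear independence.} The linear part of $X_\varpi$ is a nonzero multiple of $x\mapsto x(t_\varpi)^8$, since $\varpi\nmid\pi w_1gH$. The linear part of $Y$ is a nonzero multiple of $x\mapsto x(t_0)$, since $\pi\nmid gH$ and $\pi'(t_0)\neq0$. Hence the linear parts of all the conjugates are nonzero multiples of the functions
\[
x=\sum_{j<d_2}x_jT^j\ \longmapsto\ x(t)^{2^i}=\sum_{j<d_2}\bigl(t^{2^i}\bigr)^j\,x_j^{2^i},
\]
for distinct pairs $(t,i)$ with $t\in\kk$ and $0\le i<\nu$. The functions $x_j^{2^i}$ with $0\le j<d_2$ and $0\le i<\nu$ form a basis of $V^*$. Using the Vandermonde determinant for each $i$ separately, we conclude that any $d_2$ or fewer of these linear parts are independent.

\emph{Step 6: conclusion.} For large $N$ we have $r<n_0\le\lambda N/8\le d_2/2$. So Proposition~\ref{prop:expsum} applies with $d_2$ in place of $d$. By~\eqref{eq:parameters}, it bounds the inner sum in~\eqref{eq:sieve} by
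\[
q^{d_2}\Bigl(\bigl(1-2^{1-r}\bigr)^{\lfloor n_0/(r+1)\rfloor}+2\cdot2^{\lambda N/16-\lambda N/8}\Bigr)\ll q^{d_1-\delta'N}
\]
with some $\delta'=\delta'(q,\lambda,\eta)>0$. Summing over $g$ and over the $q^{d-d_1}$ cosets $\mathcal C$, we obtain the proposition with any positive $\delta<\min(\delta',\lambda/4)$.
\end{proof}

\subsection{Covering a progression}

\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
We may assume that $\varepsilon\le1$ and that $N$ is large. Put $\lambda=\varepsilon/20$, let $r$ be given by Proposition~\ref{prop:family}, and put
\[
K=2^r-1,\qquad\eta=\frac{\lambda}{8\nu(4K+13)},\qquad d_0=\lceil\lambda N\rceil .
\]
Choose a prime $\pi\nmid M$ of degree $\lfloor\eta N\rfloor$. This is possible because there are more than $N$ primes of that degree. We have
\begin{equation}\label{eq:room}
(4K+5)\deg\pi+8\deg\pi+8d_0\le\varepsilon N\le d .
\end{equation}
Let $\mathcal A$ be the set of all $f\in f_0+M\I_d$ with $\pi\nmid f$. The other elements of the progression number $q^{d-\deg\pi}$, which is acceptable.

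For $f\in\mathcal A$, let $u_f$ be the unique polynomial of degree less than $(4K+5)\deg\pi$ with
\[
f\equiv\phi_\pi Mu_f\pmod{\pi^{4K+5}} .
\]
The pair $(f,Mu_f)$ is $r$-adapted to $\pi$. For $y\in\I_{d_0}$ define
\[
\Theta_y(f)=f+Mu_f(\pi y)^8 .
\]
By~\eqref{eq:room}, $\Theta_y$ maps $\mathcal A$ into itself. It is injective. Indeed,
\[
\Theta_y(f)\equiv\bigl(\phi_\pi+(\pi y)^8\bigr)Mu_f\pmod{\pi^{4K+5}},
\]
and $(\phi_\pi+(\pi y)^8)M$ is coprime to $\pi$. So $\Theta_y(f)$ determines $u_f$, and hence it determines $f$. Thus $\Theta_y$ is a permutation of $\mathcal A$, and averaging over $y$ gives
\[
\sum_{f\in\mathcal A}\mu(f)=\sum_{f\in\mathcal A}q^{-d_0}\sum_{y\in\I_{d_0}}\mu\bigl(f+Mu_f(\pi y)^8\bigr).
\]
By~\eqref{eq:room} and the hypothesis $\deg M+d\le N$, condition~\eqref{eq:degrees} holds with $w=Mu_f$ and with $d_0$ in place of $d$. Proposition~\ref{prop:family} now bounds the right side by $O(q^{d-\delta N})$.
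\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mobius}]
For large $n$, the integer $d=\lfloor(n-\kappa)/2\rfloor$ is at least $\varepsilon n/3$. Split the Diophantine set into progressions by Lemma~\ref{lem:prog}, and apply Theorem~\ref{thm:mobius} to each of them.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

Put $\V=\V_n(\alpha,\beta,\kappa)$ and $s=\deg Q$. We may assume that $n$ is large. By~\eqref{eq:lambda},
\begin{equation}\label{eq:decomp}
\sum_{f\in\V}\Lambda(f)=-\sum_{k=1}^nk\,\Sigma_k,\qquad\Sigma_k=\sum_{\substack{D\in\M_k,\ B\in\M_{n-k}\\DB\in\V}}\mu(D).
\end{equation}

\subsection{Small divisors}
Let $0\le k\le n/2$. For $D\in\M_k$, the number of admissible $B$ is $C(D)=\#\V_{n-k}(D\alpha,\beta,\kappa)$. We apply Lemma~\ref{lem:size} and sum over $D$. Each product $g=hD$ is a nonzero element of $\I_{k+\kappa}$ and arises from at most $q^{o(n)}$ pairs $(h,D)$. So Lemma~\ref{lem:count}, with $L=k+\kappa$ and $L'=n-k$, gives
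\[
\sum_{D\in\M_k}\bigl|C(D)-q^{n-k-\kappa}\bigr|\le q^{o(n)}\bigl(q^k+q^{n-s}+q^{s-\kappa}\bigr)\le q^{n-\kappa-\varepsilon n+o(n)},
\]
where the last step uses~\eqref{eq:range}. The case $k=0$ shows that $\#\V\ll q^{n-\kappa}$. The sum $\sum_{D\in\M_k}\mu(D)q^{n-k-\kappa}$ equals $-q^{n-\kappa}$ for $k=1$ and vanishes for $k\ge2$. Therefore
\begin{equation}\label{eq:small}
-\sum_{1\le k\le n/2}k\,\Sigma_k=q^{n-\kappa}+O\bigl(q^{n-\kappa-\varepsilon n+o(n)}\bigr).
\end{equation}

\subsection{Large divisors}
Let $n/2<k\le n$, so that $\kappa\le(1-2\varepsilon)k$. For fixed $B$, the admissible $D$ form the set $\V_k(B\alpha,\beta,\kappa)$. Corollary~\ref{cor:mobius} is uniform in $B\alpha$, and it gives
\begin{equation}\label{eq:large}
\Sigma_k\ll q^{-\delta k}\,\#\{(D,B)\in\M_k\times\M_{n-k}:\ DB\in\V\}\le q^{-\delta n/2+o(n)}\,\#\V
\end{equation}
with $\delta=\delta(q,\varepsilon)>0$.

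\subsection{Conclusion}
Inserting~\eqref{eq:small} and~\eqref{eq:large} into~\eqref{eq:decomp}, we obtain Theorem~\ref{thm:main} with any positive $c<\min(\varepsilon,\delta/2)$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:half}]
The convergents $a_i/Q_i$ of $\alpha$ satisfy $|\alpha-a_i/Q_i|\le|Q_i|^{-2}$, and the degrees $s_i=\deg Q_i$ tend to infinity. The irrationality exponent of $\alpha$ is $1+\limsup s_{i+1}/s_i$; see~\cite[\S2.3]{Molla}. We take $\kappa=\lceil\theta n\rceil$. Then every prime counted in~\eqref{eq:primecount} satisfies $\nrm{\alpha\pi+\beta}<|\pi|^{-\theta}$.

(a) Let $\varepsilon=\frac12(\frac12-\theta)$ and $n=\lceil3s_i/2\rceil$. For large $i$ we have $\kappa+\varepsilon n\le n/2\le s_i\le2n/3$. So~\eqref{eq:range} holds with $Q=Q_i$, and~\eqref{eq:primecount} provides solutions of arbitrarily large degree.

(b) By hypothesis $\limsup s_{i+1}/s_i<1/\theta$. Choose $\varepsilon>0$ so small that
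\[
\theta+2\varepsilon<\frac12\qquad\text{and}\qquad\limsup_{i\to\infty}\frac{s_{i+1}}{s_i}<\frac{1-\varepsilon}{\theta+2\varepsilon}.
\]
For every large $n$, the interval $[(\theta+2\varepsilon)n,(1-\varepsilon)n]$ then contains some $s_i$, and~\eqref{eq:range} holds with $Q=Q_i$.
\end{proof}

\section{Limits of the method}\label{sec:limits}

\subsection{\texorpdfstring{The exponent $\frac12$}{The exponent 1/2}}
The conjecture $\theta(\alpha)\ge1$ of~\cite{Molla} is not proved here. In~\eqref{eq:decomp} we can count cofactors when $k<n-\kappa$, and we can use cancellation along progressions when $k>\kappa$. As explained in~\cite[\S10.1]{Molla}, these two ranges leave a gap once $\kappa>n/2$. Theorem~\ref{thm:mobius} already covers progressions of every positive relative length, so a larger exponent would need information of a different kind.

\subsection{Odd characteristic}
The deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:mobius} works in any characteristic, with $\psi$ any nontrivial additive character of $\Fq$. For odd $p$ and $q>3^{4p}$, the estimate of Sawin and Shusterman~\cite[Theorem~5.1]{SS2}, in the form~\cite[Theorem~6.2]{Molla} with $\zeta=1$ and $\varpi=1/(4p)$, states that
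\[
\sum_{x\in\I_d}\mu(f_0+Mx)\ll9^N\,q^{d(1-1/(4p))}\qquad(M\ne0,\ \ \deg f_0\le N,\ \ \deg M\le N).
\]
This gives the conclusion of Theorem~\ref{thm:mobius} when $q>9^{4p/\varepsilon}$ and $\varepsilon\le1$. Hence Corollary~\ref{cor:half}(a) also holds for odd $q$ that are large in terms of $p$ and $\theta$. In particular, the number $\sqrt2-1$ in~\cite[Corollary~1.7]{Molla} can be replaced by $\frac12$, with a larger threshold for $q$.

Our method does not reach small fields of odd characteristic. There $\mu$ is described by a quadratic multiplicative character instead of an additive one, and Proposition~\ref{prop:expsum} does not apply. A proof of Theorem~\ref{thm:mobius} for those fields would give the exponent $\frac12$ over every finite field.

\end{document}
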